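\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\La}{\mathfrak{a}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Ln}{\mathfrak{n}}
\newcommand{\Lu}{\mathfrak{u}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\BG}{\mathbf{G}}
\newcommand{\BH}{\mathbf{H}}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\renewcommand{\phi}{\varphi}

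\begin{document}

\title[NIL-affine actions of finite covolume]{NIL-affine actions of finite covolume and the generalized Auslander conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study properly discontinuous groups $\Ga$ of affine transformations of a simply connected nilpotent Lie group $N$. We show that if $\Ga$ preserves volume, has finite covolume and has reductive linear holonomy, then $\Ga$ is virtually polycyclic and cocompact. This proves the generalized Auslander conjecture for volume-preserving reductive holonomy, in every dimension and for every $N$, with compactness weakened to finite volume. The proof compares a lower and an upper bound for the self-intersections of a large box in $\Ga\backslash N$. For arbitrary linear holonomy we deduce that a volume-preserving NIL-affine crystallographic group is virtually polycyclic if and only if the unipotent radical of its Zariski closure acts freely on $N$.
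\end{abstract}

\maketitle

\section{Introduction}

One of the origins of post-Lie algebra structures is the theory of crystallographic groups. Let $N$ be a connected and simply connected nilpotent Lie group with Lie algebra $\Ln$, and let $\Aff(N)=N\rtimes\Aut(N)$. Simply transitive subgroups of $\Aff(N)$ give rise to post-Lie algebra structures on pairs $(\Lg,\Ln)$, and they are the continuous counterparts of the virtually polycyclic crystallographic subgroups, see \cite{BDV,BUR}. Dekimpe \cite{DEK} proved that every virtually polycyclic group acts crystallographically on some $N$. The \emph{generalized Auslander conjecture} of Burde, Dekimpe and Deschamps \cite{BDD} asserts that no other groups do. For $N=\R^n$ this is Auslander's conjecture \cite{AUS}. On the level of Lie algebras, semisimplicity is known to be very restrictive: Burde, Dekimpe and Monadjem \cite{BDM} showed that $\Lg\cong\Ln$ whenever $\Lg$ is complex semisimple. For discrete groups the situation is more delicate, since Margulis \cite{MAR} found properly discontinuous affine actions whose linear part is Zariski dense in $SO(2,1)$. \\[0.2cm]
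Auslander's conjecture was proved in dimension three by Fried and Goldman \cite{FG}, and up to dimension six by Abels, Margulis and Soifer \cite{AMS3}. These results were extended to $\Aff(N)$ in \cite{BDD,DP}. In higher dimensions the conjecture is known for special linear parts, for example for subgroups of $O(n,1)$ \cite{GK} and $O(n,2)$, and for groups whose simple factors have real rank at most one, see \cite{TOM,AMS3} and the references there. Linear parts which are Zariski dense in $O(p,q)$ were studied in \cite{AMS2}, and Anosov linear parts in \cite{CHO}. \\[0.2cm]
Our main result is Theorem \ref{main}. It says that a properly discontinuous, volume-preserving subgroup of $\Aff(N)$ with finite covolume and reductive linear holonomy is virtually polycyclic and cocompact. There is no restriction on $N$, on the real rank or on the representation, and the group is not assumed to be finitely generated. In particular, semisimple linear holonomy forces the group to be a finite extension of a lattice in $N$. For arbitrary linear holonomy we obtain a criterion in terms of the unipotent radical, see Theorem \ref{crit}. We do not prove the full conjecture. It remains open for groups which do not preserve volume, and for groups whose unipotent radical does not act freely. \\[0.2cm]
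The proof is a counting argument. Let $e^{\rho(\ga)}$ be the product of those singular values of the linear part of $\ga$ which exceed $1$, and let $B_R\subseteq N$ be a box of volume about $R^D$. If the covolume is finite, then the sum of $e^{-\rho(\ga)}$ over all $\ga$ with $\ga B_R\cap B_R\neq\emptyset$ is at least a constant times $R^D$. We show that this sum is $O(R^{D-1+\ep})$ if the linear holonomy is reductive, faithful and discrete. \\[0.2cm]
In section $2$ we recall the generic product of Quint \cite{QUI}, which is related to a lemma of Abels, Margulis and Soifer \cite{AMS1}, and estimate its translational part. In section $3$ we show that properness bounds the growth of the linear holonomy by $e^{\rho}$. The control of long products used there goes back to \cite{MAR,AMS2}. In section $4$ we prove the upper bound. As in the work of Dal'bo, Otal and Peign\'e \cite{DOP} on Kleinian groups, a set of too large weight would generate too many distinct words. Here the number of ways to write a word is bounded by means of the action on $N$. Section $5$ contains the applications.

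\section{Generic products in $\Aff(N)$}

Let $N$ be a connected and simply connected nilpotent Lie group. We identify $N$ with $\Ln$ by the exponential map. Then automorphisms are linear, and Haar measure is Lebesgue measure. An element $x\ell\in N\rtimes\Aut(N)$ acts by $y\mapsto x\,\ell(y)$, and $L(x\ell)=\ell$ is its linear part.

\begin{defi}
Let $\Ga\le\Aff(N)$ act properly discontinuously on $N$. It is called \emph{crystallographic} if $\Ga\backslash N$ is compact. It has \emph{finite covolume} if it preserves Haar measure and there is an integrable function $\theta\ge0$ on $N$ with $\sum_{\ga}\theta(\ga x)=1$ for all $x$. It has \emph{reductive linear holonomy} if the Zariski closure of $L(\Ga)$ is reductive.
\end{defi}

The integral of $\theta$ is the volume of $\Ga\backslash N$, and for measurable $\psi\ge0$ we have
\begin{equation}\label{unfold}
\int_N\psi(x)\,dx=\int_N\theta(x)\sum_{\ga\in\Ga}\psi(\ga x)\,dx.
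\end{equation}
Volume-preserving crystallographic groups have finite covolume, and finite covolume passes to subgroups of finite index. \\[0.2cm]
Until the end of section $4$ we assume that $n=\dim N\ge1$ and that the following holds.
\begin{itemize}
\item[$(*)$] The group $\Ga\le\Aff(N)$ acts properly discontinuously and preserves volume. The map $L$ is injective on $\Ga$ with discrete image. The Zariski closure $\BG$ of $L(\Ga)$ is connected and reductive, and $L(\Ga)$ lies in the identity component $G$ of the Lie group $\BG(\R)$.
\end{itemize}
The letter $C$ denotes constants $\ge1$ which depend only on $\Ga$ and on the choices made in this section. They may change from line to line. Constants $C(r)$ may also depend on $r$. \\[0.2cm]
By \cite{MO1} there is an inner product on $\Ln$ for which $G$ is closed under transposition. Let $\Ln=\Ln^1\supset\dots\supset\Ln^s\supset0$ be the lower central series, and let $V_j$ be the orthogonal complement of $\Ln^{j+1}$ in $\Ln^j$. The spaces $V_j$ are $G$-invariant. Let $K=G\cap O(\Ln)$, let $\La$ be a maximal abelian space of symmetric elements in the Lie algebra of $G$, with closed Weyl chamber $\La^+$, and let $A=e^{\La}$. The Cartan projection $\mu\colon G\to\La^+$ is defined by $\ell\in Ke^{\mu(\ell)}K$. Choose an orthonormal basis $e_1,\dots,e_n$ of $\Ln$ with $e_i\in V_{d_i}$ and $He_i=\chi_i(H)e_i$ for $H\in\La$. Put
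\[
D=\sum_i d_i,\qquad \|H\|=\max_i|\chi_i(H)|,\qquad \rho(H)=\frac12\sum_i|\chi_i(H)|.
\]
For $\ga\in\Ga$ we write $\mu(\ga)=\mu(L(\ga))$, and we evaluate functions on $\La$ at $\ga$ by way of $\mu$. For example, $\rho(\ga)=\rho(\mu(\ga))$. \\[0.2cm]
For $x=\sum x_j$ with $x_j\in V_j$ let $|x|=\max_j\|x_j\|^{1/j}$, where $\|x_j\|$ is the Euclidean norm, and let $B_R=\{x: |x|\le R\}$. All radii will be at least $1$. The box $B_R$ is invariant under $K$ and under inversion, and its volume is proportional to $R^D$. By properness, any given point is mapped into $B_r$ by at most $C(r)$ elements of $\Ga$. Since $\Ga$ preserves volume, we have $\sum\chi_i=0$. Hence $\prod\min(1,e^{\chi_i})=e^{-\rho}$, and
\begin{equation}\label{overlap}
C^{-1}R^De^{-\rho(\mu(\ell))}\le\vol(\ell(B_R)\cap B_R)\le CR^De^{-\rho(\mu(\ell))}\qquad(\ell\in G).
\end{equation}
For $I\subseteq\{1,\dots,n\}$ let $N_I$ be the span of the $e_i$ with $i\in I$. It need not be a subgroup. For $x\in N_I$ we have
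\[
|e^H(x)|\le\la_I(H)|x|,\qquad\text{where }\la_I(H)=\max_{i\in I}e^{\chi_i(H)/d_i}\text{ and }\la_\emptyset=0.
\]

\begin{lem}\label{split}
We have $|xy|\le C(1+|x|+|y|)$ for all $x,y\in N$. For every $I$, each $x\in N$ is uniquely a product $x=x'x''$ with $x'\in N_I$ and $x''\in N_{I^c}$, and then $|x'|,|x''|\le C(1+|x|)$.
\end{lem}

\begin{proof}
Give $V_j$ the weight $j$. By the Baker-Campbell-Hausdorff formula, the $V_j$-component of $xy$ is $x_j+y_j$ plus a polynomial of weighted degree at most $j$ in the components of index less than $j$. This gives the first claim. It also allows us to solve $x=x'x''$ for $x'_j$ and $x''_j$ by induction on $j$, with the stated bounds.
\end{proof}

The next lemma is essentially due to Quint \cite{QUI}. We include a proof, since we need part $(b)$ in this form.

\begin{lem}\label{generic}
There are a finite set $F\subseteq\Ga$ and a compact set $\Omega\subseteq G$ with the following property. For every pair $\ga,\ga'\in\Ga$ we can choose $f\in F$ such that $\ga*\ga':=\ga f\ga'$ satisfies:
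\begin{itemize}
\item[$(a)$] $\|\mu(\ga*\ga')-\mu(\ga)-\mu(\ga')\|\le C$.
\item[$(b)$] If $L(\ga*\ga')=ke^Zk'$ with $k,k'\in K$ and $Z\in\La^+$, then $L(\ga')=ce^{\mu(\ga')}k'$ for some $c\in\Omega$.
\item[$(c)$] For $p\in\Ga$ and $Y\in\La$ there are at most $C$ pairs with $\ga*\ga'=p$ and $\|\mu(\ga')-Y\|\le1$.
\end{itemize}
\end{lem}

\begin{proof}
For a simple restricted root $\alpha$ let $\Lu_\alpha$ be the nilradical of the corresponding maximal parabolic subalgebra. The top exterior power of $\Lu_\alpha$ generates an irreducible algebraic representation $\pi_\alpha$ of $G$. Let $\om_\alpha$ and $\om^-_\alpha$ be its highest and lowest restricted weights, with unit weight vectors $v_\alpha$ and $v^-_\alpha$ for the natural inner product. We have
\[
\|\pi_\alpha(\ell)\|=e^{\om_\alpha(\mu(\ell))},\qquad \|\pi_\alpha(\ell)^{-1}\|=e^{-\om^-_\alpha(\mu(\ell))}.
\]
An element of $\La$ is determined by the values of the $\om_\alpha$ and by its central component, and the central component of $\mu$ is a homomorphism. \\[0.2cm]
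Let $S_\alpha,S'_\alpha$ be endomorphisms of norm one of the space of $\pi_\alpha$. By irreducibility, each condition $S_\alpha\pi_\alpha(\ell)S'_\alpha\neq0$ defines a nonempty Zariski open subset of $\BG$. So some $\ell\in L(\Ga)$ satisfies all of them. By compactness there is a finite set $F$ such that, for every choice of the $S_\alpha,S'_\alpha$, some $f\in F$ satisfies $\|S_\alpha\pi_\alpha(L(f))S'_\alpha\|\ge1/C$ for all $\alpha$. Applying this to the normalized images of $\ga$ and $\ga'$ we obtain $(a)$. \\[0.2cm]
For $(b)$ let $Y=\mu(\ga')$ and
\[
c=L(\ga')k'^{-1}e^{-Y}=L(\ga f)^{-1}ke^{Z-Y}.
\]
The first expression gives $\|cv_\alpha\|\le1$. The second one, together with $(a)$, gives $\|cv_\alpha\|\ge1/C$ and $\|cv^-_\alpha\|\le C$. Let $c=k''e^Hu$ be the Iwasawa decomposition. The central component of $H$ is zero and $\|cv_\alpha\|=e^{\om_\alpha(H)}$, so $H$ is bounded. Hence the tuple $(uv^-_\alpha)_\alpha$ is bounded. The stabilizer of $(v^-_\alpha)_\alpha$ lies in the opposite minimal parabolic subgroup, so it meets the unipotent Iwasawa factor trivially. Orbits of unipotent groups are closed. So the orbit map is proper, and $u$ is bounded. \\[0.2cm]
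If $\ga'_1$ and $\ga'_2$ occur in $(c)$, then $L(\ga'_1)L(\ga'_2)^{-1}$ lies in a fixed compact set by $(b)$. By $(*)$ this leaves at most $C$ choices for $\ga'$, and $\ga$ is determined by $p$, $\ga'$ and $f$.
\end{proof}

We fix such a product $*$. Products of several factors are always bracketed from the left. To measure translational parts we define
\[
\CB(r,R)=B_R\,G\,B_r=\{g\in N\rtimes G : g(B_r)\cap B_R\neq\emptyset\}.
\]
In the situation of Lemma \ref{generic}$(b)$ put
\[
\hat\ga=k^{-1}\ga fc,\qquad \hat\ga'=c^{-1}\ga'k'^{-1},\qquad Y=\mu(\ga'),\qquad X=Z-Y.
\]
Then $\|X-\mu(\ga)\|\le C$, and the linear parts of $\hat\ga$ and $\hat\ga'$ are $e^X$ and $e^Y$. If $\ga\in\CB(r,R)$ and $\ga'\in\CB(r',R')$, we obtain
\begin{equation}\label{normal}
k^{-1}(\ga*\ga')k'^{-1}=\hat\ga\hat\ga',\qquad \hat\ga\in B_R\,e^XB_{Cr},\qquad \hat\ga'\in B_{CR'}\,e^YB_{r'}.
\end{equation}

\begin{lem}\label{compose}
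Let $\ga\in\Ga\cap\CB(r,R)$ and $\ga'\in\Ga\cap\CB(r',R')$. For every $I$ we have $\ga*\ga'\in\CB(r'',R'')$, where
\begin{align*}
r''&=C\big(r'+(r+R')\la_{I^c}(-\mu(\ga'))\big),\\
R''&=C\big(R+(r+R')\la_I(\mu(\ga))\big).
\end{align*}
\end{lem}

\begin{proof}
By \eqref{normal} we have $\hat\ga\hat\ga'\in B_Re^Xme^YB_{r'}$ with $|m|\le C(r+R')$. Write $m=m'm''$ as in Lemma \ref{split}. Then $e^Xme^Y=e^X(m')\cdot e^{X+Y}\cdot e^{-Y}(m'')$, and the claim follows.
\end{proof}

\section{Growth of the linear holonomy}

\begin{defi}
Let $J\subseteq\{1,\dots,n\}$ and $r,b\ge1$. An element $h\in\Ga$ is called \emph{$(J,r,b)$-hyperbolic} if $h\in\CB(r,re^b)$, and
\[
\chi_i(h)\ge3sb\ \text{ for } i\in J,\qquad \chi_i(h)\le b\ \text{ for } i\notin J.
\]
\end{defi}

Recall that $s$ is the nilpotency class of $N$, so that $1\le d_i\le s$.

\begin{lem}\label{long}
There are constants $b_0,C_1\ge1$ such that the following holds for $b\ge b_0$. If $h_1,\dots,h_j$ are $(J,r,b)$-hyperbolic, then $g=h_1*\dots*h_j$ lies in $\CB(C_1r,re^{2jb})$. Moreover $\chi_i(g)\ge2jsb$ for $i\in J$, and $\chi_i(g)\le2jb$ for $i\notin J$.
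\end{lem}

\begin{proof}
The bounds for $\chi_i(g)$ follow from Lemma \ref{generic}$(a)$ if $b_0$ is large. Let $C$ be the constant of Lemma \ref{compose} and let $C_1=2C$. We use induction on $j$ and apply that lemma to $g*h_{j+1}$ with $I=J^c$. For large $b_0$ it gives
\begin{align*}
r''&\le C\big(r+(C_1r+re^b)e^{-3b}\big)\le C_1r,\\
R''&\le C\big(re^{2jb}+(C_1r+re^b)e^{2jb}\big)\le re^{2(j+1)b}.\qedhere
\end{align*}
\end{proof}

\begin{rem}\label{gap}
Let $b_1=b_0(3s)^n$. The $n+1$ open intervals $(b,3sb)$ with $b=b_0(3s)^m$, $0\le m\le n$, are disjoint. So for a given $h$ one of them contains no $\chi_i(h)$. Hence $\Ga\cap\CB(r,r)$ is a union of at most $C$ sets, each of which consists of $(J,r,b)$-hyperbolic elements for one $J$ and one $b\in[b_0,b_1]$.
\end{rem}

\begin{defi}
A \emph{packet} is a finite nonempty set $P\subseteq\Ga$, together with a \emph{center} $H_P\in\La$ such that $\|\mu(\ga)-H_P\|\le1$ for all $\ga\in P$.
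\end{defi}

Let $P$ and $P'$ be packets. By Lemma \ref{generic}$(a)$ and $(c)$, the set $P*P'$ contains a packet $P''$ with
\begin{equation}\label{packets}
|P''|\ge|P|\,|P'|/C,\qquad \|H_{P''}-H_P-H_{P'}\|\le C.
\end{equation}
We call $P''$ a product of $P$ and $P'$.

\begin{prop}\label{growth}
Every packet satisfies $|P|\le Ce^{\rho(H_P)}$.
\end{prop}

\begin{proof}
Choose $r$ with $P\subseteq\CB(r,r)$. By Remark \ref{gap} we may assume that all elements of $P$ are $(J,r,b)$-hyperbolic with $b_0\le b\le b_1$. Let $P_j$ be a product of $j$ copies of $P$ and let $R_j=re^{2jb}$. Then $|P_j|\ge(|P|/C)^j$. Every $g\in P_j$ satisfies $\rho(g)\le j(\rho(H_P)+C)$, and by Lemma \ref{long} it has the form $x\ell y$ with $|x|\le R_j$ and $|y|\le C_1r$. So $g(B_{Cr})\cap B_{CR_j}$ contains $x\cdot(\ell(B_1)\cap B_1)$. Each point lies in at most $C(r)$ of the sets $g(B_{Cr})$. By \eqref{overlap} we obtain
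\[
(|P|/C)^j\,e^{-j(\rho(H_P)+C)}\le C(r)\,e^{2jb_1D}.
\]
Now take $j$-th roots and let $j\to\infty$. The resulting constant does not depend on $r$.
\end{proof}

We next determine which weights can be large on packets that nearly attain this bound. Fix signs $\epsilon_1,\dots,\epsilon_n\in\{\pm1\}$, and put
\[
\beta_i=\epsilon_i\chi_i,\qquad \kappa(H)=\sum_i\max(0,-\beta_i(H)).
\]
The \emph{cost} of a packet is
\[
\Delta(P)=\rho(H_P)+\kappa(H_P)-\log|P|+C_0.
\]
The functions $\rho$ and $\kappa$ are subadditive. So by Proposition \ref{growth} and \eqref{packets} we can fix $C_0$ so large that
\[
\Delta(P)\ge1+\kappa(H_P),\qquad \Delta(P'')\le\Delta(P)+\Delta(P')
\]
for all packets $P,P'$ and their products $P''$.

\begin{defi}
An index $i$ is called \emph{slow} if $\beta_i(H_P)/\Delta(P)$ is bounded above on the set of all packets. Otherwise it is called \emph{fast}. Let $I_0$ be the set of slow indices, and let $I_\pm$ be the set of fast indices with $\epsilon_i=\pm1$.
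\end{defi}

Since $-\beta_i\le\kappa$, we have
\begin{equation}\label{slow}
|\chi_i(H_P)|\le C\Delta(P)\qquad(i\in I_0).
\end{equation}
Let $\sigma=\sum_{i\in I_0}\beta_i$ and $D_0=\sum_{i\in I_0}d_i$. Fix $\eta>0$ such that $\eta|\sigma(H_P)|\le\Delta(P)$ for all packets, and put
\[
\phi=\rho+\kappa-\eta\sigma.
\]
This function is subadditive and Lipschitz, and every packet satisfies
\begin{equation}\label{phi}
e^{-2\Delta(P)}\le|P|\,e^{-\phi(H_P)}\le C.
\end{equation}

\begin{lem}\label{marker}
Assume that there is a fast index, and let $\de>0$. Then there are $r\ge1$ and $\tau_0$ such that for every $\tau\ge\tau_0$ there exist packets
\[
P\subseteq\CB(r,e^{\de\tau}),\qquad P'\subseteq\CB(e^{\de\tau},r)
\]
of cost at most $\de\tau$, whose centers satisfy $\beta_i\ge\tau$ for all fast $i$.
\end{lem}

\begin{proof}
Let $\nu>0$ be small. For each fast $i$ choose a packet $Q_i$ with $\Delta(Q_i)\le\nu t_i$, where $t_i=\beta_i(H_{Q_i})$. Then $t_i\ge1/\nu$. Let $T=\max t_i$, and let $Q$ be a product of $\lceil T/t_i\rceil$ copies of each $Q_i$. There are at most $2n\nu T$ factors, and the sum of their costs is at most $2n\nu T$. Hence $\Delta(Q)\le2n\nu T$. On the center of each factor, $\beta_i$ is at least the negative of the cost. So we have
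\begin{align*}
\beta_i(H_Q)&\ge T-C\nu T\ge T/2&&\text{for fast } i,\\
|\chi_i(H_Q)|&\le C\nu T&&\text{for slow } i.
\end{align*}
Choose $r_0$ with $Q\subseteq\CB(r_0,r_0)$. Let $b=C\nu T$ with a sufficiently large $C$, so that in particular $b\ge b_0$. For small $\nu$, all elements of $Q$ are $(I_+,r_0,b)$-hyperbolic. \\[0.2cm]
We have $\mu(\ga^{-1})=\iota\mu(\ga)$, where $\iota$ is the opposition involution. It is linear, and the eigenvalues of $\iota H$ are the negatives of those of $H$. So $Q^{-1}$ is a packet with center $\iota H_Q$, and its elements are $(J,r_0,b)$-hyperbolic for $J=\{i:\chi_i(\iota H_Q)\ge T/2\}$. \\[0.2cm]
Let $\tau\ge T$ and $j=\lceil4\tau/T\rceil$. Let $P$ be a product of $j$ copies of $Q$, and let $P'$ be the inverse of a product of $j$ copies of $Q^{-1}$. Both packets have at least $(|Q|/C)^j$ elements, and their centers lie within $Cj$ of $jH_Q$. So their cost is at most $j(\Delta(Q)+C)\le C\nu\tau$, and their centers satisfy $\beta_i\ge j(T/2-C)\ge\tau$ for fast $i$. Finally, $P$ and $P'^{-1}$ lie in $\CB(C_1r_0,r_0e^{C\nu\tau})$ by Lemma \ref{long}. Now choose $\nu$ with $C\nu<\de$, and then $\tau_0$ large.
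\end{proof}

\section{Self-intersections of large boxes}

We keep the signs $\epsilon_i$ and the notation of the last section. The following lemma is the main step of the proof.

\begin{lem}\label{parse}
Let $\CA\subseteq\Ga$ be finite and nonempty. Let $1\le r\le R$, $b\ge b_0$ and $b_0\le b'\le b_1$, and let $J$ be a set of indices. Assume that all $h,h'\in\CA$ satisfy the following conditions.
\begin{itemize}
\item[$(1)$] $h\in\CB(r,re^b)\cap\CB(re^b,r)$.
\item[$(2)$] $\beta_i(h)\ge3sb$ for fast $i$, and $|\chi_i(h)|\le b$ for slow $i$.
\item[$(3)$] $h$ is $(J,R,b')$-hyperbolic.
\item[$(4)$] $|\chi_i(h)-\chi_i(h')|\le1$ for slow $i$.
\end{itemize}
Then $\sum_{h\in\CA}e^{-\phi(h)}\le C(r)R^{D_0}$.
\end{lem}

\begin{proof}
Let $\CA_j$ be the set of all products $h_1*\dots*h_j$ with $h_i\in\CA$, and let $S_j=\sum_{g\in\CA_j}e^{-\phi(g)}$. We claim that every $p\in\Ga$ has at most $M=C(r)R^{D_0}$ factorizations
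\[
p=g*h,\qquad g\in\CA_j,\ h\in\CA.
\]
The claim gives $S_{j+1}\ge S_jS_1/(CM)$, because $\phi(g*h)\le\phi(g)+\phi(h)+C$. On the other hand, $\CA_j$ is a union of polynomially many packets as $j\to\infty$. So $S_j$ grows at most polynomially by \eqref{phi}. It follows that $S_1\le CM$, as required. \\[0.2cm]
To prove the claim, put
\[
N^{\le}=N_{I_0\cup I_-},\qquad N^{\ge}=N_{I_0\cup I_+},\qquad N^0=N_{I_0},\qquad N'=N_{J^c}.
\]
If $e_m$ occurs in $[e_i,e_l]$, then $\chi_m=\chi_i+\chi_l$. So the gaps in $(2)$ and $(3)$ show that these four sets are subgroups. They are normalized by $A$. Fix a Cartan decomposition $L(p)=ke^Zk'$ and let $\hat p=k^{-1}pk'^{-1}$. By \eqref{normal}, each factorization gives $\hat p=\hat g\hat h$, where $\hat g$ and $\hat h$ have linear parts $e^X$ and $e^Y$, with $Y=\mu(h)$. \\[0.2cm]
\emph{Step 1: For each factorization there is $z\in B_{Cr}$ such that the coset $N^0Az\hat h$ depends only on $\hat p$.} By $(1)$ and $(2)$ the elements of $\CA$ are $(I_+,r,b)$-hyperbolic. So Lemma \ref{long} gives $\hat g\in xe^XB_{Cr}$ with $|x|\le re^{2jb}$ and $\la_{I_+}(-X)\le Ce^{-2jb}$. Split $x$ according to $N=N^{\le}N_{I_+}$, and move the second factor to the right of $e^X$. This gives
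\[
\hat g\in N^{\le}e^Xm,\qquad |m|\le Cr.
\]
Similarly we have $\hat h\in B_{Cr}e^Yy$ with $|y|\le re^b$. Split $y$ according to $N=N_{I_-}N^{\ge}$, and move the first factor to the left of $e^Y$. By $(2)$ this gives $\hat h\in m'N^{\ge}A$ with $|m'|\le Cr$. Write $mm'=m_1m_2$ with $m_1\in N^{\le}$ and $m_2\in N_{I_+}$. Put $z=m_2m'^{-1}$ and $\tilde h=z\hat h$. Then $|z|\le Cr$, and
\[
\tilde h\in N^{\ge}A,\qquad \hat p\tilde h^{-1}=\hat gm'm_2^{-1}\in N^{\le}A.
\]
For two factorizations we obtain $\tilde h_1\tilde h_2^{-1}\in N^{\ge}A\cap N^{\le}A=N^0A$. \\[0.2cm]
\emph{Step 2: We have $\tilde h\in B_{CR}\,e^Yq$, where $q\in N$ depends only on $\hat p$.} By $(3)$, the first argument of Step 1 gives $\hat g\in N'e^Xm''$ with $|m''|\le CR$. Since $b'\le b_1$, we also have $m''\hat h\in B_{CR}e^YB_{R}$. Split the left factor according to $N=N'N_J$, and move its $N_J$-part to the right of $e^Y$. Then split the resulting right factor in the same way, and move its $N'$-part to the left of $e^Y$. Here $\la_J(-Y)\le1$ and $\la_{J^c}(Y)\le e^{b_1}$. So we obtain
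\[
m''\hat h=x'e^Yq,\qquad x'\in N'\cap B_{CR},\quad q\in N_J.
\]
Hence $\hat p\in N'e^Zq=e^ZN'q$, and $q$ is determined by $\hat p$ by Lemma \ref{split}. Finally $\tilde h=zm''^{-1}x'e^Yq$, and $r\le R$. \\[0.2cm]
\emph{Step 3: Counting.} Split the left factor in Step 2 according to $N=N^0N_{I_0^c}$. This gives
\[
\tilde h=w\,e^Yvq,\qquad w\in N^0\cap B_{CR},\quad v\in N_{I_0^c}.
\]
By Step 1 the coset $N^0v$ is the same for all factorizations. By Lemma \ref{split}, so is $v$. Fix $Y_0\in\mu(\CA)$, and associate to each factorization the set
\[
E=\{x\in N^0 : w\cdot e^{Y-Y_0}(x)\in B_1\}.
\]
By $(4)$, it is contained in $N^0\cap B_{CR}$ and has Haar measure at least $1/C$ in $N^0$. If $x\in E$, then $\tilde h=zc^{-1}hk'^{-1}$ maps the point $(vq)^{-1}\cdot e^{-Y_0}(x)$ into $B_1$. So $h$ maps the point
\[
k'^{-1}\big((vq)^{-1}\cdot e^{-Y_0}(x)\big)
\]
into $B_{Cr}$. This point does not depend on the factorization, and $h$ determines $g$ up to $|F|$ choices. By properness, each $x$ lies in $E$ for at most $C(r)$ factorizations. The measure of $N^0\cap B_{CR}$ is at most $CR^{D_0}$, and the claim follows.
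\end{proof}

\begin{thm}\label{count}
Assume $(*)$ and let $\ep>0$. Then, as $R\to\infty$,
\[
\sum_{\ga\in\Ga\cap\CB(R,R)}e^{-\rho(\ga)}=O(R^{D-1+\ep}).
\]
\end{thm}

\begin{proof}
It is enough to fix the signs $\epsilon_i$ and to sum over those $\ga$ with $\beta_i(\ga)\ge0$ for all $i$. For these we have $\rho(\ga)=\phi(\ga)+\eta\sigma(\ga)$. Suppose first that all indices are slow. Then $\sigma(\ga)=2\rho(\ga)$, and by \eqref{phi} a packet of such elements with center $H$ contributes at most $Ce^{-2\eta\rho(H)}$. Since $\rho$ is a norm on $\La$, the sum is bounded independently of $R$. \\[0.2cm]
So we may assume that there is a fast index. Then $D_0\le D-1$. For $t=0,1,2,\dots$ let $\Ga_t$ be the set of those $\ga$ in our sum with $t\le\sigma(\ga)<t+1$. It is finite by properness, and $|\chi_i(\ga)|\le t+1$ for $\ga\in\Ga_t$ and slow $i$. Put
\[
u=t+1+\log R,\qquad \tau=4su.
\]
Let $\de>0$ be small, and let $r$, $P$ and $P'$ be given by Lemma \ref{marker}. The constants $C$ below do not depend on $\de$, $t$ or $R$. We take $R$ large in terms of $\de$, so that $\tau\ge\tau_0$, $\de\tau\ge1$ and $r\le e^{\de\tau}$. For $a'\in P'$, $\ga\in\Ga_t$ and $a\in P$ put
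\[
\ga_1=a'*\ga,\qquad h=\ga_1*a.
\]
We check the hypotheses of Lemma \ref{parse} for these elements $h$. By \eqref{slow} we have $|\chi_i(a)|,|\chi_i(a')|\le C\de\tau$ for slow $i$. Hence $\beta_i(h)\ge2\tau-C\ge6su$ for fast $i$, and $|\chi_i(h)|\le t+1+C\de\tau\le2u$ for slow $i$. This is $(2)$ with $b=2u$. Next we use Lemma \ref{compose} in three ways. \\[0.2cm]
First take $I=\{i:\epsilon_i=-1\}$ in both products. All factors $\la$ which occur are at most $e^{C\de\tau}$. So we have
\[
\ga_1,\,h\in\CB(R_1,R_1),\qquad R_1=Re^{C\de\tau}.
\]
Secondly, use this bound for $\ga_1$, and take $I=I_0\cup I_-$ in the second product. We have $\la_I(\mu(\ga_1))\le e^{t+1+C\de\tau}$ and $\la_{I_+}(-\mu(a))\le Ce^{-4u}$. For small $\de$ this gives
\[
h\in\CB(Cr,e^{2u}).
\]
Thirdly, take $I=I_-$ in both products. Then $\la_I(\mu(a'))$ and $\la_I(\mu(\ga_1))$ are at most $Ce^{-4u}$, while $\la_{I^c}(-\mu(\ga))\le e^{t+1}$ and $\la_{I^c}(-\mu(a))\le e^{C\de\tau}$. This gives $\ga_1\in\CB(e^{u+C\de\tau},Cr)$, and then
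\[
h\in\CB(e^{2u},Cr).
\]
So $(1)$ holds with $Cr$ in place of $r$. By Remark \ref{gap}, the set $\CA$ of all elements $h$ is a union of at most $Cu^n$ subsets which also satisfy $(3)$ and $(4)$, with $R_1$ in place of $R$. Therefore
\[
\sum_{h\in\CA}e^{-\phi(h)}\le C(r)\,u^nR_1^{D_0}.
\]
By Lemma \ref{generic}$(c)$, the element $h$ determines $(\ga_1,a)$ up to $C$ choices. Since $\mu(\ga)$ lies within $C$ of $\mu(\ga_1)-H_{P'}$, also $\ga_1$ determines $(a',\ga)$ up to $C$ choices. Moreover $\phi(h)\le\phi(H_{P'})+\phi(\ga)+\phi(H_P)+C$. Summing over $a$ and $a'$ and using \eqref{phi}, we obtain
\[
\sum_{\ga\in\Ga_t}e^{-\rho(\ga)}\le e^{-\eta t}\sum_{\ga\in\Ga_t}e^{-\phi(\ga)}\le C(r)\,e^{-\eta t}\,u^n\,e^{C\de u}R^{D_0}.
\]
We choose $\de$ with $C\de<\min(\ep,\eta)$. Then the sum over all $t$ is $O(R^{D_0+\ep})$.
\end{proof}

\begin{cor}\label{infinite}
A group satisfying $(*)$, with $\dim N\ge1$, does not have finite covolume.
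\end{cor}

\begin{proof}
Assume that it does, and let $m(x)$ be the number of $\ga\in\Ga$ with $\ga x\in B_R$. By \eqref{unfold} we have
\[
\int\theta m=\vol(B_R),\qquad \int\theta m^2=\int_{B_R}m=\sum_{\ga\in\Ga}\vol(\ga(B_R)\cap B_R).
\]
If $\ga(B_R)$ meets $B_R$, then $\ga=x\ell y$ with $x,y\in B_R$. The intersection then lies in $x\cdot(\ell(B_{CR})\cap B_{CR})$, so its volume is at most $CR^De^{-\rho(\ga)}$ by \eqref{overlap}. The Cauchy-Schwarz inequality and Theorem \ref{count} give
\[
\vol(B_R)^2\le\int\theta\cdot\int\theta m^2=O(R^{2D-1/2}).
\]
This is a contradiction, because $\vol(B_R)$ is proportional to $R^D$.
\end{proof}

\section{The generalized Auslander conjecture}

We now drop the assumption $(*)$. We will use two classical results. By Mostow \cite{MO2}, a real linear algebraic group is the semidirect product of its unipotent radical and a reductive Levi subgroup, and every reductive subgroup is conjugate into this Levi subgroup by an element of the unipotent radical. By a theorem of Auslander, see \cite[Theorem 8.24]{RAG}, if $\Ga$ is a discrete subgroup of a Lie group $M$ and $S$ is a closed connected solvable normal subgroup of $M$, then the closure of the image of $\Ga$ in $M/S$ has a solvable identity component.

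\begin{thm}\label{main}
Let $N$ be a connected and simply connected nilpotent Lie group. Let $\Ga\le\Aff(N)$ be a properly discontinuous, volume-preserving group of finite covolume with reductive linear holonomy. Then $\Ga$ is virtually polycyclic and $\Ga\backslash N$ is compact.
\end{thm}

\begin{proof}
We use induction on $\dim N$, the case $\dim N=0$ being trivial. Passing to a subgroup of finite index, we may assume that the Zariski closure $\BG$ of $L(\Ga)$ is connected, and that $L(\Ga)$ lies in the identity component $G$ of $\BG(\R)$. Let $\BH$ be the Zariski closure of $\Ga$. It maps onto $\BG$, so its unipotent radical is $U=\BH\cap N$. After conjugation by an element of $N$ we have $\BH=U\rtimes\BG$. \\[0.2cm]
We first show that $U=N$. Let $\Lu$ be the Lie algebra of $U$. Choose a $G$-invariant complement $W_j$ of $(\Lu\cap\Ln^j)+\Ln^{j+1}$ in $\Ln^j$, and let $W=\bigoplus W_j$. As in Lemma \ref{split}, the multiplication map $U\times W\to N$ is unitriangular with respect to the lower central series. So it is a measure-preserving bijection. In these coordinates $\ga$ acts by $(x,w)\mapsto(\ga x,L(\ga)w)$. Let $O\subseteq U$ be a compact neighborhood of $1$. Since $\Ga$ acts properly on $U$, the number of $\ga$ which map a given point into $O\times W$ is bounded. By \eqref{unfold}, the set $O\times W$ has finite volume. Hence $W=0$ and $U=N$. Now let $T=\Ga\cap N$. \\[0.2cm]
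\emph{Case 1: $T\neq1$.} The discrete group $T$ is a cocompact lattice in its Zariski closure $N_T$, and it is polycyclic, see \cite[Chapter II]{RAG}. The group $N_T$ is normalized by $\Ga$, and hence by $\BH=N\rtimes\BG$. So $\Ga/T$ acts on $N/N_T$ by affine transformations, with reductive linear holonomy. This action is properly discontinuous, because the map $T\backslash N\to N/N_T$ is proper, surjective and equivariant. In particular its kernel is finite. Conjugation by $\Ga$ preserves the lattice $T$, and hence the Haar measure of $N_T$. So $\Ga/T$ preserves the volume of $N/N_T$. If $\bar\theta$ denotes the integral of $\theta$ along the cosets of $N_T$, then the sum of the $\Ga/T$-translates of $\bar\theta$ is the constant $\vol(T\backslash N_T)$. So the covolume is finite. By induction, $\Ga/T$ is virtually polycyclic and acts cocompactly. The same then holds for $\Ga$. \\[0.2cm]
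\emph{Case 2: $T=1$.} Then $L$ is injective on $\Ga$. Let $Z$ be the identity component of the center of $G$, and let $\ga=x\ell\in\Ga$ with $\ell\in Z$. The commutators of $\ga$ with elements of $\Ga$ lie in $T$. So $\ga$ centralizes $\Ga$, hence $\BH$, and hence $N$. This means that $\ell$ is conjugation by $x^{-1}$, which is unipotent. Central elements of $\BG$ are semisimple, so $\ell=1$ and $\ga=1$. Thus $\Ga$ embeds into the semisimple group $G/Z=(N\rtimes G)/NZ$. By Auslander's theorem, the Lie algebra of the closure of its image is solvable. By Zariski density it is an ideal, so it is zero. Hence the image of $\Ga$ in $G/Z$ is discrete, and so is $L(\Ga)$. Therefore $(*)$ holds. This contradicts Corollary \ref{infinite}, so Case 2 does not occur.
\end{proof}

For semisimple holonomy we obtain the conclusion of Bieberbach's first theorem. It may be viewed as a discrete counterpart of the rigidity theorem in \cite{BDM}.

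\begin{cor}
Let $\Ga\le\Aff(N)$ be properly discontinuous, and assume that the Zariski closure of $L(\Ga)$ is semisimple. If $\Ga\backslash N$ is compact or has finite volume, then $L(\Ga)$ is finite and $\Ga\cap N$ is a lattice in $N$.
\end{cor}

\begin{proof}
The determinant has absolute value $1$ on a semisimple algebraic group, so $\Ga$ preserves volume. By Theorem \ref{main} the Zariski closure of $L(\Ga)$ is virtually solvable, and hence finite. So $\Ga\cap N$ has finite index in $\Ga$ and acts cocompactly.
\end{proof}

Since $N$ is arbitrary in Theorem \ref{main}, the theorem also applies to many groups whose linear holonomy is not reductive, already for $N=\R^n$.

\begin{thm}\label{crit}
Let $\Ga\le\Aff(N)$ be a volume-preserving crystallographic group, and let $U$ be the unipotent radical of its Zariski closure. Then the following statements are equivalent.
\begin{itemize}
\item[$(1)$] $\Ga$ is virtually polycyclic.
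\item[$(2)$] $\dim U=\dim N$.
\item[$(3)$] $U$ acts freely on $N$.
\end{itemize}
\end{thm}

\begin{proof}
The group $\Ga$ is finitely generated and linear. So we may assume that it is torsion-free, and then its cohomological dimension is $\dim N$. Write its Zariski closure as $U\rtimes\BG$ with $\BG$ reductive. By Mostow's theorem $\BG$ is conjugate into $\Aut(N)$, so it fixes a point $x_0$. The orbit $Ux_0$ is closed, $\Ga$-invariant and diffeomorphic to a Euclidean space. Its dimension is at least the cohomological dimension of $\Ga$. Hence $U$ acts transitively on $N$. The stabilizers in $U$ are connected, so $(2)$ and $(3)$ are equivalent. \\[0.2cm]
Assume $(1)$. By \cite[Lemma 4.36]{RAG}, the unipotent radical of the Zariski closure of a polycyclic linear group has dimension at most the Hirsch length. The Hirsch length of $\Ga$ is $\dim N$, and we obtain $(2)$. \\[0.2cm]
Assume $(3)$. The orbit map identifies $U$ with $N$, and $\Ga$ with a crystallographic subgroup of $\Aff(U)$. Its linear part is Zariski dense in the image of $\BG$ in $\Aut(U)$, which is reductive. The Haar measure of $N$ is $U$-invariant, so it corresponds to a Haar measure of $U$. Now $(1)$ follows from Theorem \ref{main}.
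\end{proof}

\begin{rem}
Tomanov \cite{TOM} extended Auslander's conjecture to homogeneous spaces of real algebraic groups whose isotropy group contains a Levi subgroup. Theorem \ref{main} proves this conjecture for volume-preserving groups when the isotropy group is equal to a Levi subgroup. If the isotropy group is larger, then an element which moves a large box to meet itself can have a unipotent part that is not bounded by a power of the size of the box. Lemma \ref{compose} then no longer gives the estimates needed for Theorem \ref{count}.
\end{rem}

Compactness played no role in Theorem \ref{main}. This suggests a stronger form of the conjecture in the volume-preserving case.

\begin{qu}
Is every properly discontinuous subgroup of $\Aff(N)$ of finite covolume virtually polycyclic?
\end{qu}

\end{document}
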